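\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Main Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}

\def\hook{\upharpoonright}
\def\forces{\Vdash}
\def\ZFC{\mathsf{ZFC}}
\def\MA{\mathsf{MA}}
\def\Q{\mathbb Q}
\def\mfm{\mathfrak m}
\def\st{\mathfrak{st}}
\def\cf{{\rm cf}}
\def\ev{{\rm ev}}
\def\code{{\rm code}}
\def\Ult{{\rm Ult}}

\begin{document}

\title{The Cofinality of the First Failure of Martin's Axiom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mfm$ be the least cardinal at which Martin's Axiom fails. Kunen showed
in 1988 that $\mfm$ can be singular of cofinality $\omega_1$, leaving open
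whether it can be singular of larger cofinality. The special tree number grew
out of that work. We show that, relative to strong cardinals, $\mfm$ can be
singular of any prescribed uncountable cofinality, for instance $\omega_2$.
The proof combines a preservation theorem for finite support iterations with a
construction, by iterated ultrapowers, of a model in which many singular
cardinals of cofinality $\omega_1$ have overlapping products while countable
powers stay small.
\end{abstract}

\maketitle

\section{Introduction}

The axiom $\MA_\kappa$ says that any $\kappa$ many dense subsets of a ccc
partial order are met by one filter, and $\mfm$ is the least $\kappa$ for which
this is false. By a theorem of Baumgartner, Malitz and Reinhardt \cite{BMR},
$\mfm$ is at most the {\em special tree number} $\st$ of \cite{Switzer}, the
least size of a non-special tree of height $\omega_1$ without uncountable
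branches. Regular values of $\mfm$ are easy to arrange. Singular values are much
harder, and the main earlier results are these.

\begin{fact}\label{known}
\begin{enumerate}
\item {\rm (Fremlin and Miller, \cite[41C(d)]{Fremlin})} $\cf(\mfm)>\omega$.
\item {\rm (Kunen, \cite{Kunen})} $\mfm$ can be singular of cofinality
$\omega_1$.
\item {\rm (Koszmider, \cite{Koszmider})} $\st$ can be singular of any
uncountable cofinality.
\end{enumerate}
\end{fact}

Kunen's theorem left open whether $\omega_1<\cf(\mfm)<\mfm$ is consistent.
Landver records the problem in \cite{Landver} and examines in \cite{Remark} why
Kunen's argument does not generalize. The study of $\st$ has the same source.
As Switzer recounts in \cite{Switzer}, it was proposed by the referee of
\cite{Kunen} and taken up by Landver and Koszmider. Koszmider's models
specialize all small trees but do not provide Martin's Axiom below $\st$. We
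solve the problem for Martin's Axiom itself.

\begin{maintheorem}\label{main}
Assume there is a proper class of strong cardinals and let $\lambda>\omega_1$
be regular. It is consistent, with cardinals and cofinalities up to $\lambda$
unchanged, that $\mfm$ is singular of cofinality $\lambda$.
\end{maintheorem}

Together with Fact \ref{known} this gives a complete answer.

\begin{corollary}
Relative to strong cardinals, the possible cofinalities of a singular $\mfm$
are exactly the uncountable regular cardinals.
\end{corollary}

The Main Theorem follows from two results about what we call {\em suitable
pairs} of cardinals (Definition \ref{suitable}).

\begin{theorem}\label{ground}
Under the hypotheses of Main Theorem \ref{main} there is a model of $\ZFC$ with
the same $V_{\lambda+1}$ which has a suitable pair $(\theta,\chi)$ with
$\cf(\theta)=\lambda$.
\end{theorem}

\begin{theorem}\label{ccc}
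If $(\theta,\chi)$ is suitable then some ccc forcing makes $\mfm=\theta$.
\end{theorem}

For Theorem \ref{ccc} we follow Kunen, and Abraham and Shelah \cite{AS}, in
treating each small ccc poset by either forcing with it or adding an
uncountable antichain to it. The difficulty when $\cf(\theta)>\omega_1$ is that
an antichain of size $\aleph_1$ sees only a bounded part of the witness to the
failure of $\MA_\theta$, and bounded parts are being made $\sigma$-centered.
Our remedy is to keep the number of reals, at every intermediate stage, below
the cofinality of certain products of $\aleph_1$ many regular cardinals. This
lets us maintain a labelling of closed sets, in the spirit of the weak
Freese--Nation property \cite{FKS}, which bounds the centered subsets of the
witness.

The closest predecessor of Theorem \ref{ground} is Gitik's refutation of the
Shelah Weak Hypothesis at uncountable cofinalities \cite{Gitik}, and the use of
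Mitchell increasing extenders which overlap larger critical points is his idea.
We also need a bound on countable powers, so we give a complete construction.
It avoids Prikry type forcing and uses instead the intersection method of
Bukovsk\'y \cite{Bukovsky} and Dehornoy \cite{Dehornoy}. Iterated ultrapowers
were related to extender based forcing by Merimovich \cite{Merimovich} and
Hayut \cite{Hayut}. We also use Woodin's method of altering a Cohen generic,
for which see \cite{Cummings}.

Section 2 contains the basic definitions and two lemmas. Theorem \ref{ground}
is proved in Section 3 and Theorem \ref{ccc} in Section 4. These two sections
can be read independently. Section 5 lists some questions. For background on
forcing and on extenders see \cite{KunenBook} and \cite{Kanamori}.

\section{Introducing Suitable Pairs and Rectangular Forcing}

\begin{definition}\label{suitable}
A cardinal $\mu$ is {\em $\chi$-long} if it is the supremum of an increasing
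sequence $\langle\tau_\nu\mid\nu<\omega_1\rangle$ of uncountable regular
cardinals such that every subset of $\prod_\nu\tau_\nu$ of size ${<}\chi$ has a
strict upper bound modulo countable sets. The pair $(\theta,\chi)$ is {\em
suitable} if the following hold.
\begin{enumerate}
\item $\omega_1<\cf(\theta)<\theta<\chi$ and $\chi$ is regular.
\item $\chi^{<\chi}=\chi$, and $|\alpha|^{\aleph_0}<\chi$ for all
$\alpha<\chi$.
\item The $\chi$-long cardinals are unbounded in $\theta$.
\end{enumerate}
\end{definition}

Long cardinals are used only through the next lemma.

\begin{lemma}\label{selector}
Let $\chi$ be regular and uncountable and let $\mu$ be $\chi$-long. The
following holds in every ccc extension. If $|Y_\nu|\geq\mu$ for $\nu<\omega_1$
and $\mathcal S$ is a family of fewer than $\chi$ sets of size ${<}\mu$, then
there are $y_\nu\in Y_\nu$ such that $\{\nu\mid y_\nu\in S\}$ is countable for
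every $S\in\mathcal S$.
\end{lemma}

\begin{proof}
By the ccc, fewer than $\chi$ new members of $\prod_\nu\tau_\nu$ are bounded
pointwise by fewer than $\chi$ old ones, so $\mu$ remains $\chi$-long. Fix
injections $e_\nu:\tau_\nu\to Y_\nu$. For $S\in\mathcal S$ put
$f_S(\nu)=\sup e_\nu^{-1}[S]$ if $|S|<\tau_\nu$, and $f_S(\nu)=0$ for the
countably many other $\nu$. Let $g$ bound all the $f_S$ and put
$y_\nu=e_\nu(g(\nu))$.
\end{proof}

A closed set always means a closed subset of $2^\omega$, identified with its
tree. Inclusion of closed sets is absolute. So are intersections of families of
closed sets, since each is the intersection of a countable subfamily.

\begin{definition}
A ccc poset $\Q$ is {\em rectangular} if the following holds. Suppose that
$q_\nu\in\Q$ and that $a_\nu,b_\nu$ are closed sets for $\nu<\omega_1$, with
$a_\nu\subseteq b_{\nu'}$ whenever $q_\nu$ and $q_{\nu'}$ are compatible. Then
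there are uncountable $B,B'\subseteq\omega_1$ with $a_\nu\subseteq b_{\nu'}$
for all $\nu\in B$ and $\nu'\in B'$.
\end{definition}

The proof below verifies a form of the rectangle refining property of Larson
and Todorcevic \cite{LT}.

\begin{lemma}\label{kill}
If $\Q$ is ccc but not rectangular, then some rectangular poset of size
${\leq}\aleph_1$ adds an uncountable antichain to $\Q$.
\end{lemma}

\begin{proof}
Let $\langle q_\nu,a_\nu,b_\nu\mid\nu<\omega_1\rangle$ be a counterexample. We
claim that any uncountable $B,B'\subseteq\omega_1$ have uncountable subsets
$C,C'$ with $a_\nu\not\subseteq b_{\nu'}$ for all $\nu\in C$, $\nu'\in C'$.
After removing countably many indices, any clopen set which meets some $a_\nu$
with $\nu\in B$ meets uncountably many of them, and any clopen set which misses
some $b_{\nu'}$ with $\nu'\in B'$ misses uncountably many of them. There are
still $\nu\in B$ and $\nu'\in B'$ with $a_\nu\not\subseteq b_{\nu'}$. A clopen
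set meeting $a_\nu$ and missing $b_{\nu'}$ gives $C$ and $C'$.

Let $\mathbb K$ consist of the finite $F\subseteq\omega_1$ such that
$a_\nu\not\subseteq b_{\nu'}$ for distinct $\nu,\nu'\in F$, ordered by reverse
inclusion. Given conditions $F_\alpha$ for $\alpha<\omega_1$, pass to a
$\Delta$-system of sets of one size. Apply the claim in both directions to each
pair of positions outside the root. This gives disjoint uncountable $B,B'$ with
$F_\alpha\cup F_{\alpha'}\in\mathbb K$ for all $\alpha\in B$, $\alpha'\in B'$.
Hence $\mathbb K$ is ccc and rectangular below every condition. By the ccc some
condition forces the union of the generic filter to be uncountable, and this
union indexes an antichain of $\Q$.
\end{proof}

\section{The Ground Model}

We iterate extenders whose critical points are not increasing, and adjoin to
the limit model functions which recover the generators of each step. Cohen
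generics conceal the points at which these functions take their intended
values. The main task is to show that certain generators remain regular.

All models in this section are countable transitive models of $\ZFC$ of the
form $L[A]$ for a set of ordinals $A$. Iterates are then definable from set
parameters, and the models we obtain by adjoining functions to them are again
of this form.

\subsection{The Iteration}

\begin{definition}\label{setting}
A {\em setting of length $\eta$} over a model $V$ consists of the following,
all of which except $G$ belong to $V$.
\begin{enumerate}
\item An inaccessible $\delta$ and a set $\Sigma\subseteq\delta$ of
inaccessibles, called {\em levels}. Every level exceeds $|\Sigma|$ and $\eta$.
\item A set $I\subseteq\eta$ and $(\kappa_\xi,\delta_\xi)$-extenders $E_\xi$
for $\xi\in I$. The $\kappa_\xi$ are distinct levels. Each
$\delta_\xi\geq\delta$ is inaccessible and exceeds
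$\sup_{\zeta\in I\cap\xi}\delta_\zeta$. The ultrapower by $E_\xi$ contains
$V_{\delta_\xi}$ and sends $\kappa_\xi$ above $\delta_\xi$.
\item An ordinal $\Lambda\geq\sup_\xi\delta_\xi$ and functions
$G_\sigma:\Lambda\to V_\sigma$ for $\sigma\in\Sigma$. The sequence $G$ of these
is $V$-generic for the full support product whose $\sigma$-th factor consists
of the partial functions $\Lambda\to V_\sigma$ of size ${\leq}\sigma$.
\end{enumerate}
\end{definition}

The product is $\delta$-cc, and its restriction to the levels ${\geq}\sigma$ is
$\sigma^+$-closed.

Let $M_0=V$. Put $M_{\xi+1}=\Ult(M_\xi,j_{0\xi}(E_\xi))$ if $\xi\in I$ and
$M_{\xi+1}=M_\xi$ otherwise, and take direct limits at limit stages. The
embeddings are $j_{\alpha\xi}:M_\alpha\to M_\xi$. We use the following standard
facts. The iterates are well-founded, and $j_{0\xi}(\delta_\xi)=\delta_\xi$.
For $\xi\in I$ the model $M_{\xi+1}$ is closed under
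$j_{0\xi}(\kappa_\xi)$-sequences in $M_\xi$, and $j_{\xi,\xi+1}$ is continuous
at every regular cardinal of $M_\xi$ other than its critical point.

For $\zeta\in I\cap\xi$ put $\tau^\xi_\zeta=j_{\zeta+1,\xi}(\delta_\zeta)$.
Checking the case $\xi=\zeta+1$ shows that
\begin{equation}\label{order}
j_{0\xi}(\sigma)<\tau^\xi_\zeta<j_{0\xi}(\kappa_\zeta)
\quad\text{for all levels }\sigma<\kappa_\zeta .
\end{equation}
In particular $\tau^\xi_\zeta$ is never the image of a level.

A {\em cut} is a limit ordinal $\gamma<\delta$ which is not a level. It is {\em
just below} the level $\sigma$ if $\Sigma\cap\sigma\subseteq\gamma<\sigma$.
Every level has such a cut. The {\em upper setting} of $\gamma$ keeps only the
levels above $\gamma$, with their extenders and generic functions. Its objects
are written with bars, as in $\bar G$, $\bar M_\xi$ and $\bar j_{\alpha\xi}$.

\begin{lemma}\label{pieces}
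Every partial function $f\in V$ from $V_\gamma$ into $\bar M_\xi$ is the union
of at most $|\eta|+\aleph_0$ functions belonging to $\bar M_\xi$.
\end{lemma}

\begin{proof}
By induction on $\xi$. At a successor step, split $f$ into functions in the
previous model and use closure of the ultrapower. At a limit $\xi$, split $f$
according to a stage $\alpha<\xi$ at which its value has a preimage, and apply
the inductive hypothesis to the function giving the preimages. Then use that
$\bar j_{\alpha\xi}(g)=\bar j_{\alpha\xi}\circ g$ for every partial function
$g\in\bar M_\alpha$ on $V_\gamma$.
\end{proof}

All the ultrafilters below are $|\eta|^+$-complete and countably complete. So
$f$ may always be {\em replaced} by a function in $\bar M_\xi$ on a set of
measure one.

\begin{lemma}\label{factor}
There are elementary embeddings $\pi_\xi:\bar M_\xi\to M_\xi$ with $\pi_0$ the
identity and $\pi_\xi\circ\bar j_{\alpha\xi}=j_{\alpha\xi}\circ\pi_\alpha$.
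Every element of $M_\xi$ has the form $\pi_\xi(f)(a)$, where $f\in\bar M_\xi$
is a function on $V_\gamma$ and $a\in j_{0\xi}(V_\gamma)$.
\end{lemma}

\begin{proof}
If $\kappa_\xi<\gamma$ put $\pi_{\xi+1}=j_{\xi,\xi+1}\circ\pi_\xi$. The
representation persists because the new generators lie in
$j_{0,\xi+1}(V_\gamma)$. If $\kappa_\xi>\gamma$ put
$\pi_{\xi+1}=\pi_\xi\hook\bar M_{\xi+1}$. An element $\pi_\xi(f)(a)$ of
$M_{\xi+1}$ can be represented with $f$ taking values in $\bar M_{\xi+1}$, and
then $f\in\bar M_{\xi+1}$ by closure. At limits take the induced map, and note
that $j_{\alpha\xi}(\pi_\alpha(f)(a))
=\pi_\xi(\bar j_{\alpha\xi}(f))(j_{\alpha\xi}(a))$.
\end{proof}

Let $\ell_\xi$ be the ultrapower embedding of $V[\bar G]$ given by the system
of ultrafilters $\{X\subseteq V_\gamma\mid a\in j_{0\xi}(X)\}$ for
$a\in j_{0\xi}(V_\gamma)$. The model $V[\bar G]$ has no new functions from
$V_\gamma$ to $V$, and $\pi_\xi$ agrees with $j_{0\xi}$ on $V_{\gamma+1}$. So
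$\ell_\xi$ extends $\pi_\xi$, by the last two lemmas.

Suppose $g\in V[\bar G]$ maps an ordinal into $\bar M_\xi$, and $k$ is any
elementary extension of $\pi_\xi$ to a transitive model containing $g$. Then
\begin{equation}\label{unique}
k(g)(\pi_\xi(f)(a))=\pi_\xi(g')(a)
\end{equation}
whenever the left side is defined, where $g'\in\bar M_\xi$ is a restriction of
$g\circ f$ with $a\in\pi_\xi({\rm dom}\,g')$. Hence $k(g)=\ell_\xi(g)$. We call
this {\em uniqueness of lifts}.

\subsection{Adjoining the Generators}

A level is {\em unused at $\xi$} if it is not $\kappa_\zeta$ for any
$\zeta\in I\cap\xi$. For such a level $\sigma$ put
$G^\xi_\sigma=\ell_\xi(G_\sigma)$, using a cut just below $\sigma$. The choice
of this cut does not matter, by uniqueness of lifts.

By recursion on $\xi$ we define functions
$h^\xi_\zeta:j_{0\xi}(\delta_\zeta)\to\tau^\xi_\zeta$ for $\zeta\in I\cap\xi$
such that
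\begin{equation}\label{commute}
h^\xi_\zeta(j_{\alpha\xi}(x))=j_{\alpha\xi}(h^\alpha_\zeta(x))
\quad\text{for }\zeta<\alpha\leq\xi .
\end{equation}
Let $h^\xi$ and $G^\xi$ be the sequences of the $h^\xi_\zeta$ and of the
$G^\xi_\sigma$, and put $N_\xi=M_\xi[h^\xi,G^\xi]$. For a cut $\gamma$, the
model $N^\gamma_\xi$ is formed in the same way from only those $h^\xi_\zeta$
and $G^\xi_\sigma$ with $\kappa_\zeta>\gamma$ and $\sigma>\gamma$.

We need a way of evaluating finite expressions. For a sequence of functions $h$
define a partial function $\ev_h$ by
\[
\ev_h\langle x\rangle=x,\qquad
\ev_h\langle c,\zeta,d\rangle=\ev_h(c)\big(h_\zeta(\ev_h(d))\big).
\]

At limit stages \eqref{commute} defines $h^\xi$, and at steps outside $I$
nothing changes. Suppose $\xi\in I$. Write $\kappa=\kappa_\xi$ and
$j=j_{\xi,\xi+1}$, and let $\gamma$ be just below $\kappa$. We show in Lemma
\ref{upper} that the ultrapower of $N^\gamma_\xi$ by $j_{0\xi}(E_\xi)$ extends
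$j$, and we call it $j$ as well. Let $\ev$ be evaluation for the sequence
$\langle h^\xi_\zeta\mid\kappa_\zeta>\kappa\rangle$. Define
$r:j(\delta_\xi)\to\delta_\xi$ by
\[
r(j(x))=x,\qquad
r(x)=\ev\big(j(G^\xi_\kappa)(x)\big)\ \text{ for }x\notin{\rm ran}(j),
\]
with value $0$ if the last expression is not an ordinal below $\delta_\xi$. Put
\[
h^{\xi+1}_\xi=r,\qquad
h^{\xi+1}_\zeta=
\begin{cases}
j(h^\xi_\zeta)&\text{if }\kappa_\zeta>\kappa,\\
h^\xi_\zeta\circ r\hook j_{0,\xi+1}(\delta_\zeta)&\text{if }\kappa_\zeta<\kappa,
\end{cases}
\]
again with value $0$ where the composition is undefined. In the second case the
values of $h^\xi_\zeta$ lie below the critical point of $j$ by \eqref{order}.
So \eqref{commute} is maintained.

\begin{lemma}\label{upper}
The recursion is well defined. For every cut $\gamma$, the embedding $\ell_\xi$
sends $\bar h^\xi_\zeta$ to $h^\xi_\zeta$ and $\bar G^\xi_\sigma$ to
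$G^\xi_\sigma$. Hence it maps $\bar N_\xi$ elementarily into $N^\gamma_\xi$.
\end{lemma}

\begin{proof}
First consider an unused level $\sigma>\gamma$ and a cut $\gamma'\geq\gamma$
just below it. An immediate induction shows that the map of Lemma \ref{factor}
for $\gamma'$ is the composition of the corresponding map of the upper setting
of $\gamma$ with the map for $\gamma$. Uniqueness of lifts now gives
$\ell_\xi(\bar G^\xi_\sigma)=G^\xi_\sigma$.

The rest is proved by induction on $\xi$, simultaneously for the setting and
its upper settings. Assume the lemma at $\xi\in I$ and take a cut just below
$\kappa=\kappa_\xi$. The model $V[\bar G]$ has no new $\kappa$-sequences, and
$\bar M_\xi$ was formed using only critical points above $\kappa$. So
$\bar N_\xi$ and $\bar M_\xi$ have the same subsets of $\kappa$. By Lemma
\ref{pieces} for the cut $\kappa+\omega$, each function
$\kappa\to\bar M_\xi$ in $\bar N_\xi$ agrees with a function in $\bar M_\xi$
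almost everywhere, for each ultrafilter of $\bar j_{0\xi}(E_\xi)$. These
statements transfer by $\ell_\xi$. Thus $j=j_{\xi,\xi+1}$ extends as required,
and $h^{\xi+1}$ is defined.

Now let $\gamma$ be any cut. If $\kappa>\gamma$ then $\ell_{\xi+1}=\ell_\xi$.
The formula which defines $\bar h^{\xi+1}$ in $\bar N_\xi$ defines the
corresponding part of $h^{\xi+1}$ in $N^\gamma_\xi$, so elementarity applies.
If $\kappa<\gamma$ then $\bar h^{\xi+1}=\bar h^\xi$, and $j\circ\ell_\xi$ is an
elementary extension of $\pi_{\xi+1}$ to $\bar N_\xi$. So uniqueness of lifts
applies.

Finally let $\xi$ be a limit, let $\zeta<\alpha<\xi$, and let
$x=\pi_\alpha(f)(a)$ be in the domain of $h^\alpha_\zeta$. Choose
$g'\subseteq\bar h^\alpha_\zeta\circ f$ as in \eqref{unique}, so that
$h^\alpha_\zeta(x)=\pi_\alpha(g')(a)$. By \eqref{commute} for the upper setting,
$\bar j_{\alpha\xi}(g')\subseteq\bar h^\xi_\zeta\circ\bar j_{\alpha\xi}(f)$.
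Therefore
\[
\ell_\xi(\bar h^\xi_\zeta)(j_{\alpha\xi}(x))
=\pi_\xi(\bar j_{\alpha\xi}(g'))(j_{\alpha\xi}(a))
=j_{\alpha\xi}(h^\alpha_\zeta(x)).
\]
This is the equation which defines $h^\xi_\zeta$.
\end{proof}

\begin{lemma}\label{tail}
If $\alpha\leq\xi$ then $N_\xi\subseteq N_\alpha$, and $j_{\alpha\xi}$ is
definable in $N_\alpha$.
\end{lemma}

\begin{proof}
The iteration from stage $\alpha$ on is definable in $M_\alpha$. Let $\gamma$
be just below an unused level $\sigma$. The map
$m:\ell_\alpha(f)(a)\mapsto\ell_\xi(f)(j_{\alpha\xi}(a))$ is elementary and
$m\circ\ell_\alpha=\ell_\xi$. It is the ultrapower of $\ell_\alpha(V[\bar G])$
by the ultrafilters on $j_{0\alpha}(V_\gamma)$ derived from $j_{\alpha\xi}$,
and this system belongs to $M_\alpha$. By Lemma \ref{pieces}, transferred by
$\ell_\alpha$, functions with values in $M_\alpha$ may be replaced by functions
in $M_\alpha$. So $G^\xi_\sigma=m(G^\alpha_\sigma)$ can be computed in
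$N_\alpha$, uniformly in $\sigma$ and $\xi$. The recursion defining $h^\xi$
from $h^\alpha$ can then be carried out in $N_\alpha$.
\end{proof}

\begin{lemma}\label{codes}
Every $x\in M_\xi$ equals $\ev_{h^\xi}(j_{0\xi}(c))$ for some $c\in V$. If
$\delta'>\sup_{\zeta\in I\cap\xi}\delta_\zeta$ is an inaccessible
${\geq}\delta$ and $x\in V_{\delta'}$, then $c$ can be taken in $V_{\delta'}$.
\end{lemma}

\begin{proof}
By \eqref{commute} the embeddings $j_{\alpha\xi}$ preserve defined values of
$\ev$, which takes care of limit stages. Let $j=j_{\xi,\xi+1}$. An element of
$M_{\xi+1}$ is
$j(f)(a)=j(f)(h^{\xi+1}_\xi(j(a)))$ for some $f\in M_\xi$ and $a<\delta_\xi$.
If $c$ and $d$ work for $f$ and $a$, then $\langle c,\xi,d\rangle$ works for
it. If the element is in $V_{\delta'}$, then $f$ can be chosen there too.
\end{proof}

\subsection{Preservation of Regular Cardinals}

\begin{theorem}\label{regular}
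For every setting of length $\eta$, the following are regular cardinals of
$N_\eta$.
\begin{enumerate}
\item $j_{0\eta}(\tau)$, for every $\tau\geq\delta$ which is regular in $V$.
\item $\tau^\eta_\zeta$, for every $\zeta\in I$.
\end{enumerate}
\end{theorem}

\begin{proof}
We argue by induction on $\eta$, for all models and settings at once. If
$\eta=0$ then $N_0=V[G]$ is a $\delta$-cc extension.

\medskip
\noindent\underline{Case 1: $\eta$ is a limit.}
Let $\tau^\eta$ be one of the listed cardinals, and write $\tau^\alpha$ for its
preimage at a sufficiently large stage $\alpha<\eta$. None of these preimages
is a critical point, so $j_{\alpha\eta}$ is continuous at $\tau^\alpha$. For
the same reason the cofinality of $\tau^\eta$ in $V[G]$ is $\tau$ in case (1)
and $\delta_\zeta$ in case (2). In both cases it exceeds $\eta$.

Let $e:\nu\to\tau^\eta$ belong to $N_\eta$, where $\nu<\tau^\eta$. For large
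$\alpha$ we have $\nu=j_{\alpha\eta}(\nu^\alpha)$ with
$\nu^\alpha<\tau^\alpha$. By Lemma \ref{tail} the function
$e\circ j_{\alpha\eta}\hook\nu^\alpha$ belongs to $N_\alpha$. By the inductive
hypothesis $\tau^\eta$ has cofinality $\tau^\alpha$ there, so this function is
bounded. The range of $e$ is the union of these at most $|\eta|$ bounded
ranges, so $e$ is bounded.

\medskip
\noindent\underline{Case 2: $\eta=\xi+1$.}
We may assume $\xi\in I$. Put $\kappa=\kappa_\xi$, $J=j_{0\xi}$ and
$j=j_{\xi,\xi+1}$, and let $i:V\to M$ be the ultrapower by $E_\xi$. Thus
$j\circ J=J\circ i$. Bars refer to a cut $\gamma$ just below $\kappa$. Put
$K=\bar j_{0\xi}$, $\pi=\pi_\xi$ and $k=j\circ\pi$. The critical points used in
$K$ exceed $\kappa$, and $\bar G^\xi_\kappa=G_\kappa$. We shall show that
$N_\eta$ is contained in a model obtained from $M$ by two settings of length
$\xi$.

\smallskip
\noindent{\em The first setting.}
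As the forcing for $\bar G$ is $\kappa^+$-closed, $i$ extends to $V[\bar G]$,
with $i(\bar G)$ generated by the pointwise image of the generic filter. By
Lemma \ref{codes} choose $\code:\delta_\xi\to V_{\delta_\xi}$ in $V[\bar G]$
such that
\begin{equation}\label{decode}
\ev_{\bar h^\xi}\big(K(\code(y))\big)=y\quad\text{for }y<\delta_\xi .
\end{equation}
Obtain $G^*$ from $i(G_\kappa)$ by changing its value at $i(y)$ to $\code(y)$,
for every $y<\delta_\xi$.

The sequence $i(\bar G)$ remains $M$-generic when $i(G_\kappa)$ is replaced by
$G^*$. This is Woodin's argument. A condition $i(p)$ is changed at no more than
$\kappa$ points, so the changed condition lies in $M$. Let $D\in M$ be dense
and open. In $M$, a given condition has at most $i(\kappa)$ alterations at
${\leq}\kappa$ points of its coordinate at level $i(\kappa)$. By
$i(\kappa)^+$-closure we can extend it so that each of these alterations
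carries the extension into $D$. Repeating this $\kappa^+$ times gives a
condition all of whose alterations lie in $D$. Such conditions are therefore
dense, and some $i(p)$ with $p$ in the generic filter is one of them.

Apply $i$ to the upper setting, truncated at $\xi$, and replace $i(G_\kappa)$
by $G^*$. This is a setting of length $\xi$ over $M$. Let $N'$ be its final
model. It is generated over $i(\bar M_\xi)$ by $i(\bar h^\xi)$, by $G^*$, and
by the sequence of the other $i(\bar G^\xi_\sigma)$. It lies in an extension of
$M$ with no new $i(\kappa)$-sequences, and it has the same $V_{\delta_\xi}$ as
$V$. By the inductive hypothesis the following are regular in $N'$:
\begin{equation}\label{list}
\delta_\xi,\qquad i(K(\tau))\ \text{ for regular }\tau\geq\delta,\qquad
i(\bar\tau^\xi_\zeta)\ \text{ for }\zeta<\xi,\ \kappa_\zeta>\kappa .
\end{equation}

\smallskip
\noindent{\em The second setting.}
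Over $N'$ take the original $\delta$ and $\Lambda$, the original extenders
$E_\zeta$ for $\zeta<\xi$, the levels
$\Sigma'=\{\kappa_\zeta\mid\zeta\in I\cap\xi\}\cup(\Sigma\cap\kappa)$, and the
original $G_\sigma$ for $\sigma\in\Sigma'$. These functions are generic over
$N'$. Indeed, a maximal antichain in $N'$ is supported on a set
$a\subseteq\Lambda$ of size ${<}\delta$. The antichain, the set $a$ and an
enumeration of $a$ all lie in $M\subseteq V$. The conditions supported on $a$
are the same in $V$ and in $N'$, so the antichain is maximal in $V$ too.

Let $J'$ be the embedding of $N'$ given by this setting and let $N''$ be its
final model. The two ground models have the same $V_{\delta_\xi}$. So $J'$
agrees with $J$ on $V_{\delta_\xi}$, and the functions adjoined in $N''$
include the original sequence $h^\xi$.

\smallskip
\noindent{\em The embeddings $J'\circ i$ and $k$ agree on $\bar M_\xi$.}
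Put $T=V_{\delta_\xi}\cap M_\xi$. By Lemma \ref{factor}, every element of
$M_\eta$ is $k(f)(a)$ for some function $f\in\bar M_\xi$ on $V_\kappa$ and some
$a\in T$. We check the same for $J'\circ i$. An element of $J'(i(\bar M_\xi))$
is $J'(g)(b)$, where $b\in T$ and $g\in N'$ maps some $V_\beta$ with
$\beta<\delta$ into $i(\bar M_\xi)$. Then $g\in M$, and by Lemma \ref{pieces}
in $M$ we may take $g\in i(\bar M_\xi)$. Write $g=i(f)(a)$ with
$f:\kappa\to\bar M_\xi$ and $a<\delta_\xi$. By Lemma \ref{pieces} again we may
take $f\in\bar M_\xi$. The element is now $J'(i(f))(J(a))(b)$, which has the
required form.

Let $X\subseteq V_\kappa$ and $a\in T$, say $a\in J(V_\beta)$ with
$\beta<\delta_\xi$. Since $k(X)=j(J(X))=J(i(X))$, we have
\[
a\in k(X)\iff a\in J(i(X)\cap V_\beta)\iff a\in J'(i(X)).
\]
So $k(f)(a)\mapsto J'(i(f))(a)$ is an isomorphism between transitive models,
and hence is the identity.

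\smallskip
\noindent{\em The model $N_\eta$ is contained in $N''$.}
We have just seen that $M_\eta\subseteq N''$. The map $k$ is the map of Lemma
\ref{factor} at stage $\eta$ for the cut $\kappa+\omega$. So by Lemma
\ref{upper} and uniqueness of lifts, the parts of $h^\eta$ and $G^\eta$ at
levels above $\kappa$ are the images under $J'\circ i$ of the corresponding
parts of $\bar h^\xi$ and $\bar G^\xi$. They therefore belong to $N''$.

If $\sigma<\kappa$ is unused then $G^\eta_\sigma=G^\xi_\sigma$. This is the
ultrapower of $G_\sigma$ by a system of ultrafilters on $V_{\gamma'}$, where
$\gamma'$ is just below $\sigma$. The second setting uses the same
ultrafilters, but with functions $V_{\gamma'}\to\Lambda$ from $N'$. Every such
function in $N'$ lies in $V$. Every such function in $V$ lies in $M$, and can
be replaced by one in $i(\bar M_\xi)\subseteq N'$. So the second setting
produces the same $G^\xi_\sigma$.

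Since $h^\xi\in N''$, it remains to prove $r\in N''$. We show that
$r(x)=\ev(J'(G^*)(x))$ for all $x<j(\delta_\xi)$, with the same convention on
the value $0$. Write $x=k(f)(c)$, where $f\in\bar M_\xi$ is an injection
$\kappa\to\delta_\xi$ and $c<k(\kappa)$. As $f$ is injective, $G^*\circ i(f)$
agrees with $\code\circ f$ on $\kappa$ and with $i(G_\kappa\circ f)$ on
$[\kappa,i(\kappa))$. For the same reason, $x\in{\rm ran}(j)$ if and only if
$c<J(\kappa)$. If $c\geq J(\kappa)$ then
\[
J'(G^*)(x)=k(G_\kappa\circ f)(c)=j(G^\xi_\kappa)(x),
\]
as required. If $c<J(\kappa)$ then $x=j(\pi(f)(c))$ and
$J'(G^*)(x)=J(\code\circ f)(c)$. Here $\code\circ f\in V$, and \eqref{decode}
gives $\ev_{\bar h^\xi}\circ K(\code\circ f)=f$. Applying $\ell_\xi$ and Lemma
\ref{upper} gives $\ev\circ J(\code\circ f)=\pi(f)$. So
$\ev(J'(G^*)(x))=\pi(f)(c)=r(x)$.

\smallskip
Finally, apply the inductive hypothesis to the second setting. The images under
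$J'$ of the cardinals in \eqref{list} are regular in $N''$. These images are
$\delta_\xi=\tau^\eta_\xi$, the cardinals $j_{0\eta}(\tau)$, and the
$\tau^\eta_\zeta$ with $\kappa_\zeta>\kappa$. The cardinals
$\tau^\xi_\zeta=\tau^\eta_\zeta$ with $\kappa_\zeta<\kappa$ are regular in
$N''$ by part (2). So all of them are regular in $N_\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ground}]
Let $I=\eta=\lambda\cdot\omega_1$. For $\nu<\omega_1$ and $\beta<\lambda$ write
$\xi(\beta,\nu)=\lambda\cdot\nu+\beta$, and let $\kappa_{\xi(\beta,\nu)}$ be
the $(\omega_1\cdot\beta+\nu)$-th strong cardinal above $\lambda$. Thus the
iteration is ordered primarily by $\nu$ and the critical points primarily by
$\beta$. Let $\Sigma$ be the set of these cardinals. Choose $\delta$ and the
$\delta_\xi$ as in Definition \ref{setting}, with no $\delta_\xi$ a limit of
inaccessibles. Choose $(\kappa_\xi,\delta_\xi)$-extenders $E_\xi$ whose
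ultrapowers contain $V_{\delta_\xi}$. They send $\kappa_\xi$ strictly above
$\delta_\xi$, since the image of $\kappa_\xi$ is a limit of inaccessibles. Put
$\Lambda=\rho=\sup_\xi\delta_\xi$. Pass to $V=L[A]$, where $A$ codes
$V_{\rho+\omega}$, and take a generic $G$.

Let $W=N_\eta$ and $\chi=(\rho^+)^V$. As $M_\eta\subseteq W\subseteq V[G]$, the
model $W$ has the same $V_{\lambda+1}$ as $V$, and $\chi$ is regular in it. By
Theorem \ref{regular} each $\tau_{\beta,\nu}=\tau^\eta_{\xi(\beta,\nu)}$ is
regular in $W$. It has the cofinal subset $j_{\xi+1,\eta}[\delta_\xi]$, where
$\xi=\xi(\beta,\nu)$, so it is the supremum of the range of $h^\eta_\xi$. Hence
the whole array belongs to $W$. By \eqref{order} it increases lexicographically
in $(\beta,\nu)$. Put $\mu_\beta=\sup_\nu\tau_{\beta,\nu}$ and
$\theta=\sup_\beta\mu_\beta$. Then $\theta$ is singular of cofinality
$\lambda$ in $W$.

The ordinal $j_{0\eta}(\delta)$ is the direct limit of the ordinals
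$j_{0\xi}(\delta)\leq\delta_\xi$, so $\theta\leq j_{0\eta}(\delta)<\chi$. Since
$\rho$ is a strong limit of cofinality $\omega_1$ in $V$, and $G$ adds no
countable sequences, each $\alpha<\chi$ has at most $\rho$ countable subsets in
$V[G]$. So $|\alpha|^{\aleph_0}<\chi$ in $W$.

We check that $\mu_\beta$ is $\chi$-long in $W$. Let $\mathcal F\in W$ be a
subset of $\prod_\nu\tau_{\beta,\nu}$ of size ${<}\chi$. Below, $\xi$
abbreviates $\xi(\beta,\nu)$. For $f\in\mathcal F$ choose
$f^*\in\prod_\nu\delta_\xi$ with $f(\nu)<j_{\xi+1,\eta}(f^*(\nu))$. In $V[G]$
there are at most $\rho$ such functions, and the $\delta_\xi$ are regular and
increase to $\rho$. So some $t\in\prod_\nu\delta_\xi$ bounds all the $f^*$
modulo countable sets, and $t\in V$ by closure. Define
$g(\nu)=h^\eta_\xi(j_{0\eta}(t)(\nu))$. Then $g\in W$, and by \eqref{commute}
and the definition of $r$,
\[
g(\nu)=j_{\xi+1,\eta}\big(j_{0\xi}(t(\nu))\big)\geq j_{\xi+1,\eta}(t(\nu)).
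\]
So $g$ bounds $\mathcal F$.

Finally add a Cohen subset of $\chi$ to $W$. This forces $\chi^{<\chi}=\chi$
and adds no sequences of length ${<}\chi$, so $(\theta,\chi)$ becomes suitable.
\end{proof}

\section{The Singular Model}

We now prove Theorem \ref{ccc}. Fix a suitable pair $(\theta,\chi)$. Put
$\lambda=\cf(\theta)$ and fix an increasing sequence
$\langle\mu_\beta\mid\beta<\lambda\rangle$ of $\chi$-long cardinals cofinal in
$\theta$. Fix also $Z\subseteq2^\omega$ of size $\aleph_1$ which meets every
nonempty clopen set uncountably. Call a closed set {\em thick} if it contains
uncountably many points of $Z$.

\subsection{The Witness}

For a family $\mathcal X$ of closed sets let $\mathbb A(\mathcal X)$ consist of
the pairs $(u,U)$, where $u\subseteq\mathcal X$ is finite and $U\neq2^\omega$
is a clopen set disjoint from $\bigcup u$. A condition is extended by enlarging
both coordinates. This poset is $\sigma$-centered. Its generic closed set is
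the complement of the union of the sets $U$ in the generic filter.

First add closed sets $c_{\gamma,n}$ for $\gamma<\lambda$ and $n<\omega$, by
the finite support product of copies of $\mathbb A(\{\{x\}\mid x\in Z\})$. We
call $c_{\gamma,n}$ a {\em piece of index $\gamma$}. By genericity every piece
is thick. Moreover, given $\gamma$, a finite $u\subseteq Z$ and a clopen
$U\neq2^\omega$ disjoint from $u$, some piece of index $\gamma$ contains $u$
and misses $U$.

Next add closed sets $F_y$ for $y<\theta$, by the finite support product whose
$y$-th factor is $\mathbb A(\{c_{\gamma,n}\mid y<\mu_\gamma,\ n<\omega\})$.
Call the resulting model $W_\lambda$. For a closed set $D$, in this or any
later model, put
\[
Y(D)=\{y<\theta\mid D\subseteq F_y\}.
\]
A finite $\Gamma\subseteq\lambda$ {\em covers} $D$ if $D$ is contained in a
finite union of pieces with indices in $\Gamma$.

\begin{lemma}\label{base}
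The following hold in $W_\lambda$.
\begin{enumerate}
\item Every $F_y$ is thick.
\item Suppose $\emptyset\neq u\subseteq Z$ and $v\subseteq\mu_\gamma$ are
finite and $u\subseteq\bigcap_{y\in v}F_y$. Then
$u\subseteq c_{\gamma,n}\subseteq\bigcap_{y\in v}F_y$ for some $n$.
\item If $D$ is closed and $|Y(D)|>\mu_\beta$, then $D$ is covered by a finite
set of indices above $\beta$.
\item If $X$ is thick, then some countable subset of $\lambda$ meets every
finite set which covers $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (1) and (2) follow by density from the stated properties of the pieces.

For (3), $D$ depends on only countably many coordinates of the second product.
Choose $y\in Y(D)$ outside these with $y\geq\mu_\beta$. A condition $(u,U)$ in
coordinate $y$ with $D\not\subseteq\bigcup u$ can be extended so that $U$ meets
$D$. So $D\subseteq\bigcup u$ for some $(u,U)$ in the generic filter, and all
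the pieces in $u$ have indices above $\beta$.

We first prove (4) in the extension by the first product. There $X$ depends on
countably many indices. Suppose finitely many pieces have indices outside this
countable set. Any condition mentions only finitely many points of $Z$, so it
can be extended to exclude some point of $X\cap Z$ from all these pieces. Hence
they do not cover $X$.

Now suppose a condition of the second product forces that (4) fails for
$\dot X$. Choose recursively, for $\nu<\omega_1$, stronger conditions $q_\nu$,
distinct $x_\nu\in Z$, pairwise disjoint finite sets $\Gamma_\nu$, and finite
unions $b_\nu$ of pieces with indices in $\Gamma_\nu$, such that
$q_\nu\forces x_\nu\in\dot X\subseteq b_\nu$. The product is Knaster, so the
$q_\nu$ are pairwise compatible for $\nu$ in some uncountable set $B$. Then
$\bigcap_{\nu\in B}b_\nu$ is thick and violates (4) in the first extension.
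\end{proof}

Let $\mathbb R$ be the poset of pairs $(u,v)$ of finite sets $u\subseteq Z$ and
$v\subseteq\theta$ with $u\subseteq\bigcap_{y\in v}F_y$, ordered by reverse
inclusion in both coordinates. It has size $\theta$. It is ccc in every ccc
extension of $W_\lambda$. Indeed, as $\lambda>\omega_1$, the second coordinates
of $\aleph_1$ many conditions are bounded by some $\mu_\gamma$, and Lemma
\ref{base}(2) then splits these conditions into countably many centered sets.
This poset will witness the failure of $\MA_\theta$.

\subsection{The Iteration}

Over $W_\lambda$ perform a finite support iteration of posets $\Q_\alpha$ for
$\lambda\leq\alpha<\chi$, with intermediate models $W_\alpha$. At stage
$\alpha$ a bookkeeping function presents a poset $\Q\in W_\alpha$ on an ordinal
below $\theta$. If $\Q$ is rectangular, let $\Q_\alpha=\Q$. If it is ccc but
not rectangular, let $\Q_\alpha$ be given by Lemma \ref{kill}. Otherwise let
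$\Q_\alpha$ be trivial. Thus each $\Q_\alpha$ is rectangular in $W_\alpha$ and
has size ${<}\theta$. Since $\chi^{<\chi}=\chi$, we can arrange that every
poset in $W_\chi$ on an ordinal below $\theta$ is presented at unboundedly many
stages.

\begin{lemma}\label{MA}
$\MA_\kappa$ holds in $W_\chi$ for all $\kappa<\theta$. For $\alpha<\chi$ the
model $W_\alpha$ has fewer than $\chi$ reals.
\end{lemma}

\begin{proof}
It suffices to consider a ccc poset $\Q\in W_\chi$ on an ordinal below $\theta$
together with fewer than $\theta$ dense sets. The poset is presented at some
stage after these dense sets have appeared. We added no uncountable antichain
to it, so we forced with it. For the second statement, the forcing leading to
$W_\alpha$ is ccc and has a dense subset of size at most $\theta+|\alpha|$, and
$(\theta+|\alpha|)^{\aleph_0}<\chi$.
\end{proof}

\subsection{Labelling the Closed Sets}

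We show that $|Y(X)|<\theta$ for every thick $X\in W_\chi$. Ordinals below
$\chi$ serve as {\em labels}. The {\em weight} of a label $\gamma<\lambda$ is
$\gamma$. The weight of a label $\alpha\geq\lambda$ is the least $\beta$ with
$|\Q_\alpha|<\mu_\beta$. A {\em triple} is a sequence $t=(D,\beta,\epsilon)$,
where $D$ is closed, $\beta<\lambda$, $\epsilon<\omega_1$ and
\[
|Y(D)|\geq\mu_{\beta+1+\epsilon}.
\]
A set of labels is {\em big for $t$} if it contains a label of weight above
$\beta$ or has order type above $\epsilon$. Supersets of big sets are big. We
write $X\subseteq t$ for $X\subseteq D$.

\begin{lemma}\label{labels}
For $\lambda\leq\alpha<\chi$ there is a function $s\in W_\alpha$ which assigns
a countable subset of $\alpha$ to each thick set and each triple of $W_\alpha$,
such that
\[
X\subseteq t\ \Longrightarrow\ s(X)\cap s(t)\text{ is big for }t .
\]
These functions can be chosen to extend one another.
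\end{lemma}

\begin{proof}
We choose names for the functions by recursion on $\alpha$. In $W_\lambda$ let
$s(X)$ be given by Lemma \ref{base}(4), and let $s(D,\beta,\epsilon)$ be a
finite set of indices above $\beta$ which covers $D$. If $X\subseteq D$, this
finite set covers $X$ and so meets $s(X)$. Limit stages of uncountable
cofinality add no closed sets. At the other stages, call an object {\em old} if
it belongs to an earlier model and {\em new} otherwise.

\medskip
\noindent\underline{Case 1: the step from $W_\alpha$ to $W_{\alpha+1}$.}
We prove two claims.

\smallskip
\noindent{\em Claim 1. For each new thick $X$ there is a countable
$S\subseteq\alpha$ such that $S\cap s(t)$ is big for $t$ whenever $t$ is an old
triple with $X\subseteq t$.}

Suppose $q\in\Q_\alpha$ forces that $\dot X$ is a counterexample. In $W_\alpha$
choose recursively, for $\nu<\omega_1$, conditions $q_\nu\leq q$, distinct
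$x_\nu\in Z$ and old triples $t_\nu$ with closed sets $D_\nu$. We require that
$q_\nu\forces x_\nu\in\dot X\subseteq D_\nu$ and that
\begin{equation}\label{notbig}
s(t_\nu)\cap\bigcup_{\nu'<\nu}s(t_{\nu'})\ \text{ is not big for }t_\nu .
\end{equation}
If $q_\nu$ and $q_{\nu'}$ are compatible then $x_\nu\in D_{\nu'}$. As
$\Q_\alpha$ is rectangular, there is an uncountable $B'$ such that the old set
$X'=\bigcap_{\nu\in B'}D_\nu$ is thick. Since $s(X')$ is countable, for all
large $\nu$ the set $s(X')\cap s(t_\nu)$ is contained in the set displayed in
\eqref{notbig}. For such $\nu\in B'$ this contradicts the inductive hypothesis.

\smallskip
\noindent{\em Claim 2. For each new triple $t$ there is a countable
$S\subseteq\alpha$ such that $s(X)\cap S$ is big for $t$ whenever $X$ is an old
thick set with $X\subseteq t$.}

Suppose $q$ forces that $(\dot D,\beta,\epsilon)$ is a counterexample, and put
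$\mu=\mu_{\beta+1+\epsilon}$. In $W_\alpha$ choose recursively $q_\nu\leq q$
and old thick sets $X_\nu$ such that $q_\nu\forces X_\nu\subseteq\dot D$ and
$s(X_\nu)\cap\bigcup_{\nu'<\nu}s(X_{\nu'})$ is not big for the parameters
$\beta,\epsilon$. Let $Y_\nu$ be the set of $y$ such that some extension of
$q_\nu$ forces $\dot D\subseteq F_y$. Then $|Y_\nu|\geq\mu$.

By Lemma \ref{MA} there are fewer than $\chi$ old closed sets. So Lemma
\ref{selector} gives $y_\nu\in Y_\nu$ such that, for every old closed $D'$ with
$|Y(D')|<\mu$, only countably many $\nu$ satisfy $y_\nu\in Y(D')$. Choose
$r_\nu\leq q_\nu$ forcing $\dot D\subseteq F_{y_\nu}$. If $r_\nu$ and
$r_{\nu'}$ are compatible then $X_\nu\subseteq F_{y_{\nu'}}$. So there are
uncountable $B,B'$ such that this inclusion holds for all $\nu\in B$ and
$\nu'\in B'$.

Let $D'$ be the closure of $\bigcup_{\nu\in B}X_\nu$. It is old, and
$y_{\nu'}\in Y(D')$ for all $\nu'\in B'$. Hence $|Y(D')|\geq\mu$, and
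$t'=(D',\beta,\epsilon)$ is an old triple. Since $s(t')$ is countable, for all
large $\nu\in B$ the set $s(X_\nu)\cap s(t')$ is contained in
$s(X_\nu)\cap\bigcup_{\nu'<\nu}s(X_{\nu'})$. This contradicts the inductive
hypothesis and proves the claim.

\smallskip
For a new thick $X$ let $s(X)$ be the set from Claim 1 together with $\alpha$.
For a new triple $t=(D,\beta,\epsilon)$, put into $s(t)$ the set from Claim 2
and the label $\alpha$. If $\alpha$ has weight at most $\beta$, we enlarge
$s(t)$ as follows. For $q$ in the generic filter let $D_q\supseteq D$ be the
old set $\bigcap\{F_y\mid q\forces\dot D\subseteq F_y\}$. The sets $Y(D_q)$
cover $Y(D)$, and there are fewer than $\mu_\beta$ of them. So for each
$\epsilon'<\epsilon$ we can choose $q$ such that
$t_{\epsilon'}=(D_q,\beta,\epsilon')$ is a triple. Add all the sets
$s(t_{\epsilon'})$ to $s(t)$, which stays countable.

Only the case in which $X\subseteq t$ are both new remains to be checked. Then
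$R=s(X)\cap s(t)$ contains $\alpha$. Suppose $R$ is not big for $t$. Then
$\alpha$ has weight at most $\beta$, and $R\cap\alpha$ has some order type
$\epsilon'<\epsilon$. Now $X\subseteq t_{\epsilon'}$, so
$s(X)\cap s(t_{\epsilon'})$ is big for $t_{\epsilon'}$ by Claim 1. But this set
is contained in $R\cap\alpha$, which has order type $\epsilon'$ and no label of
weight above $\beta$. This is a contradiction.

\medskip
\noindent\underline{Case 2: $\alpha$ is a limit of cofinality $\omega$.}
Every set of ground model objects in $W_\alpha$ is a countable union of sets
from earlier models. Claim 1 holds here too. Otherwise build in $W_\alpha$ a
sequence of old triples $t_\nu\supseteq X$ satisfying \eqref{notbig}. An
uncountable subsequence lies in an earlier model. The intersection of its
closed sets is old and contains $X$, so it is thick, and we reach the same
contradiction. For new $X$ let $s(X)$ be the set given by Claim 1.

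Let $t=(D,\beta,\epsilon)$ be new. As $\mu_{\beta+1+\epsilon}$ has cofinality
$\omega_1$, the set $Y(D)$ has an old subset $Y$ of that size. Then
$t'=(\bigcap_{y\in Y}F_y,\beta,\epsilon)$ is an old triple, and $X\subseteq t$
implies $X\subseteq t'$. So we may put $s(t)=s(t')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ccc}]
By Lemma \ref{MA} we have $\mfm\geq\theta$ in $W_\chi$. Let $X\in W_\chi$ be
thick. It appears at some stage below $\chi$, so $s(X)$ is defined. Choose
$\beta<\lambda$ above the weights of all labels in $s(X)$, and let $\epsilon$
be the order type of $s(X)$. If $(X,\beta,\epsilon)$ were a triple, Lemma
\ref{labels} would make a subset of $s(X)$ big for it, which is impossible.
Hence $|Y(X)|<\mu_{\beta+1+\epsilon}<\theta$.

Suppose $\MA_\theta$ holds. Then every ccc poset of size $\theta$ is
$\sigma$-centered \cite[Lemma III.3.46]{KunenBook}, so
$\mathbb R=\bigcup_{n<\omega}C_n$ with each $C_n$ centered. Let $X_n$ be the
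intersection of the $F_y$ such that $y$ occurs in a condition of $C_n$. It
contains every point of $Z$ which occurs in a condition of $C_n$. Each $F_y$ is
thick, so some $C_n$ contains $(\{x\},\{y\})$ for uncountably many $x$. For
this $n$ the set $X_n$ is thick and $y\in Y(X_n)$. Thus $\theta$ is a countable
union of sets of size ${<}\theta$, which contradicts $\cf(\theta)>\omega$.
Therefore $\mfm=\theta$.
\end{proof}

Main Theorem \ref{main} follows by applying Theorem \ref{ccc} in the model of
Theorem \ref{ground}.

\section{Conclusion and Open Questions}

Only a set of strong cardinals was used, and we have not tried to minimize this
assumption. The cardinal $\theta$ we obtain is very large, so the smallest
instance of the problem is not settled here.

\begin{question}
Is $\mfm=\aleph_{\omega_2}$ consistent?
\end{question}

By Theorem \ref{ccc} it would be enough to find a suitable pair whose first
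coordinate is $\aleph_{\omega_2}$.

In our model every tree of size ${<}\theta$ without uncountable branches is
special, so $\st\geq\theta$. The witness $\mathbb R$ is built from closed sets
and not from a tree, and we have not computed $\st$ exactly. A positive answer
to the next question would unite our theorem with Koszmider's.

\begin{question}
Is it consistent that $\mfm=\st$ and that this cardinal is singular of
cofinality greater than $\omega_1$?
\end{question}

\end{document}
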